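\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Odd}{\mathsf{Odd}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Black holes concentrating at submanifolds]{Concentration at submanifolds for the stationary Einstein equations: black holes with infinitely many horizon topologies}
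\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be an infinitesimal rotation of $\R^{D-1}$, and let $K$ be a closed $\xi$-invariant submanifold of codimension $N\ge5$ which is a non-degenerate critical point of $\int_K(1-|\xi|^2)^{(N-2)/2}$. We prove that for most small $\e>0$ the vacuum Einstein equations in dimension $D$ have a stationary, asymptotically flat black hole solution whose horizon is a tube around $K$ with radius of order $\e$. The submanifold need not be homogeneous. It follows that in every dimension $D\ge9$ infinitely many different connected manifolds occur as horizons of such black holes, and that their first Betti numbers are unbounded.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

We are concerned with the vacuum Einstein equations
\begin{equation}\label{ein}
\Ric(\mathbf g)=0
\end{equation}
for a Lorentzian metric in dimension $D\ge4$. By a \emph{stationary black hole} we mean a smooth, globally hyperbolic solution of \eqref{ein} with the following properties. Its domain of outer communications is $\R_t\times\Sigma$, and there $\mathbf g$ does not depend on $t$. The slice $\Sigma$ is spacelike and has one end, on which $\mathbf g$ differs from the Minkowski metric $\eta$ by $O(|x|^{-\nu})$, $\nu>\frac{D-3}2$, with the corresponding decay of two derivatives. Apart from this end the closure of $\Sigma$ is compact, and its boundary is the bifurcation surface of a non-degenerate Killing horizon. We call this boundary the \emph{horizon}. A basic question is which manifolds can be horizons.

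\medskip
For $D=4$ only spheres occur, by Hawking's theorem \cite{Ha}. In higher dimensions Galloway and Schoen \cite{GS} showed that, borderline cases aside, a horizon carries a metric of positive scalar curvature. This leaves infinitely many candidates in each dimension, and very few have been realized; see \cite[Section 2.1]{Re} for an early discussion of this gap. The solutions of Myers and Perry \cite{MP} have horizon $S^{D-2}$, and the five-dimensional black rings of Emparan and Reall \cite{ER} have horizon $S^1\times S^2$. These are the only connected horizons for which we know a published existence proof. More is known if one of the requirements is dropped. Khuri and Rainone \cite{KR} obtain many topologies in the presence of matter fields. Without stationarity, Dahl and Larsson \cite{DL} realize the unit normal bundle of any closed submanifold of Euclidean space of codimension at least three as an outermost apparent horizon.

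\medskip
There is also a formal theory, the blackfold approach of Emparan, Harmark, Niarchos and Obers \cite{EHNO}. It predicts that a thin black brane can be wrapped on a rotating submanifold which is critical for a weighted area. The first correction to the metric was computed in \cite{CE}, further configurations were found in \cite{AB}, and some examples were constructed numerically in \cite{KKR}. The asymptotically flat horizons in \cite{EHNO} are products of spheres, so they form a finite list in each dimension.

\medskip
In this paper we prove the blackfold prediction for non-degenerate closed submanifolds of codimension at least five, and we deduce that no finite list of horizons exists. We need some notation. Let $\xi$ be a linear Killing field of $\R^{D-1}$, and let $G\subset O(D-1)$ be a compact group which preserves $\xi$ and contains its flow. Let $K\subset\{|\xi|<1\}$ be a closed, embedded, $G$-invariant submanifold of dimension $p\ge1$. We set
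\begin{equation}\label{I}
N=D-1-p,\qquad n=N-2,\qquad V=\sqrt{1-|\xi|^2},\qquad \mathcal I(K)=\int_KV^n .
\end{equation}
We say that $K$ is a \emph{non-degenerate equilibrium} if it is a critical point of $\mathcal I$ among $G$-invariant submanifolds and the second variation has no kernel on $G$-invariant normal fields.

\begin{theorem}\label{t1}
Let $K$ be a non-degenerate equilibrium of codimension $N\ge5$. There is a set $\mathcal E\subset(0,1)$, with $|(0,\delta)\setminus\mathcal E|=O(\delta^2)$ as $\delta\to0$, such that for every $\e\in\mathcal E$ there exists a $G$-invariant stationary black hole $\mathbf g_\e$ whose horizon is diffeomorphic to the unit normal bundle of $K$. The Killing horizon is generated by $T+\xi$, where $T$ is the time translation, and has surface gravity $\kappa=n/(2\e)$. As $\e\to0$, $\mathbf g_\e$ tends to $\eta$ away from $\R\times K$.
\end{theorem}

We apply this to the three-manifolds
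\[
K_d=\{z\in\C^3:\ z_1^d+z_2^d+z_3^d=0,\ |z|=1\}.
\]
The manifold $K_d$ is a circle bundle with non-zero Euler number over a surface of genus $(d-1)(d-2)/2$.

\begin{theorem}\label{t2}
There is $d_0$ such that, for all $D\ge9$ and $d\ge d_0$, the manifold $K_d\times S^{D-5}$ is the horizon of a stationary black hole. In particular, in each dimension $D\ge9$ there are connected horizons with arbitrarily large first Betti number, and every finitely generated group is a quotient of the fundamental group of a horizon.
\end{theorem}

Theorem \ref{t1} also gives, for $N\ge5$, the horizons $S^{p_1}\times\dots\times S^{p_l}\times S^{N-1}$ with all $p_j$ odd which were predicted in \cite{EHNO}; see Section \ref{s:ex}. The restriction $N\ge5$ comes from the slow decay of the profile. The cases $N=3,4$, which would extend Theorem \ref{t2} to $D=7,8$, are not treated here.

\medskip
Near $K$, and in coordinates rotating with $\xi$, the solution has the form
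\begin{equation}\label{shape}
\mathbf g_\e\sim V^2\Big[-f\,(dt-a)^2+\gamma+\Big(\frac1f-1\Big)dr^2\Big],\qquad f=1-\Big(\frac\e r\Big)^n .
\end{equation}
Here $a$ and $\gamma$ are defined by the requirement that $f=1$ gives $\eta$, and $r$ is the $\gamma$-distance to $K$. Thus each normal space carries a Schwarzschild--Tangherlini black hole of radius $\e V$.

\medskip
Our method is the one used by Deng, Mahmoudi and Musso \cite{DMM} to concentrate solutions of the Lane--Emden--Fowler problem along minimal submanifolds. Their work extends \cite{dPMP}, and its treatment of resonance goes back to \cite{MaMo,MMP,MM}. A scale invariant profile with polynomial decay is placed along $K$. It is corrected until the error is smaller than any prescribed power of $\e$, the obstructions being removed by the Jacobi operator of $K$. A negative direction of the profile makes eigenvalues of the linearized operator cross zero again and again as $\e\to0$. Between the crossings the inverse is bounded by a fixed power of $1/\e$, and this suffices for a contraction argument. In our problem the negative direction is the mode of Gross, Perry and Yaffe \cite{GPY}, and the crossings are the static Gregory--Laflamme modes \cite{GL}. Symmetry removes them only if $G$ acts transitively on the components of $K$, which is not the case in Theorem \ref{t2}.

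Several new points arise. We regularize the horizon by passing to imaginary time, and because of the rotation this makes the metric complex. This device is due to Gibbons and Hawking \cite{GH}; it was used for an existence proof in \cite{CDK}, and a related elliptic formulation appears in \cite{AKW}. The linearized operator is then symmetric only for an indefinite pairing, so we must show that all crossings have the same sign. The field of the brane reaches spatial infinity, so the approximation has to be improved alternately near $K$ and in the whole space. Finally, the gauge condition has to be recovered at the end.

\medskip
Section \ref{s:set} introduces the coordinates and expands the equations. The approximate solutions are built in Section \ref{s:app}. In Section \ref{s:exist} we state the invertibility properties of the linearized operator and prove both theorems. These properties are established in Section \ref{s:lin}. The Appendix contains the analysis of the profile and an eigenvalue estimate on Fermat curves.

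\section{Setting up the problem in Fermi coordinates}\label{s:set}

\subsection{Notation and conventions}
Positive constants independent of $\e$ are denoted by $C$ and $c_0$, and $*$ denotes a linear combination of contractions. For a metric $g$ we write $\Delta_L=\nabla^*\nabla+\Rm*$ for the Lichnerowicz Laplacian, $\beta_gh=-\dv h+\frac12d\tr h$ for the Bianchi operator, and $\delta^*X$ for the symmetric part of $\nabla X$. On one-forms we put $\square=\nabla^*\nabla-\Ric$. We shall use the standard identities
\begin{equation}\label{ids}
\begin{gathered}
D\Ric_g[h]=\tfrac12\Delta_Lh-\delta^*\beta_gh,\qquad \beta_g\Ric(g)=0,\qquad 2\beta_g\delta^*=\square,\\
\Delta_L\delta^*X=\delta^*\square X+\mathcal L_X\Ric .
\end{gathered}
\end{equation}
They are algebraic in the jets of $g$, so they hold for complex non-degenerate $g$ as well. The brackets $\la\cdot,\cdot\ra$ are always complex bilinear.

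\subsection{The rotating frame}
In coordinates rotating with $\xi$ the field $\partial_t$ equals $T+\xi$, and where $|\xi|<1$,
\[
\eta=-dt^2+|dx+\xi\,dt|^2=V^2\big[-(dt-a)^2+\gamma\big],\qquad a=V^{-2}\xi^\flat,\quad \gamma=V^{-2}|dx|^2+a^2 .
\]
The field $\xi$ is tangent to every invariant submanifold. Hence such a submanifold has the same normal bundle for $\gamma$ as for $|dx|^2$, the form $a$ vanishes on this bundle, and
\[
\mathcal I(K)=\int_KV^{D-2}\,d\mathrm{vol}_\gamma .
\]
From now on distances, curvatures and connections along $K$ refer to $\gamma$. For a small smooth $G$-invariant normal field $\Phi$, let $K_\Phi$ be its exponential graph and let
\[
\mathbf H(\Phi)=H-(D-2)\nabla^\perp\log V ,
\]
where $H$ is the mean curvature vector of $K_\Phi$. We identify $NK_\Phi$ isometrically with $NK$, by projection followed by polar decomposition. Our hypothesis says that $\mathbf H(0)=0$ and that the elliptic self-adjoint operator $\cJ=D\mathbf H(0)$ is injective, hence bijective, on smooth $G$-invariant normal fields.

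Fix a small $r_0>0$. Fermi coordinates identify the $4r_0$-neighborhoods of $K$ and $K_\Phi$. We extend this identification, by a fixed cut-off, to a $G$-equivariant diffeomorphism of $\R^{D-1}$ equal to the identity outside a compact set, and we pull everything back by it. Thus the submanifold is always $K$, while $\eta,V,a,\gamma$ and the Cartesian coordinates depend on $\Phi$. A family $\Phi(\e,s)$, with $s$ in a small interval around $0$, is called \emph{admissible} if it is small in $C^3$ and bounded together with all its derivatives with respect to $y\in K$, $\log\e$ and $s$.

Let $r$ be a $G$-invariant function, smooth off $K$, which equals the distance to $K$ up to the value $3r_0$, is at least $3r_0$ elsewhere, and is constant near infinity. Put
\[
\rho=r/\e,\qquad f=1-\rho^{-n},\qquad \la x\ra=(1+|x|^2)^{1/2},\qquad \ell=r\la x\ra,\qquad \nu=D-\tfrac72 .
\]
Since $D\ge7$, we have $\frac{D-1}2<\nu<D-3$. We fix a cut-off $\chi=\chi(r)$ equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$.

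\subsection{Imaginary time}
We work on the $D$-dimensional manifold without boundary
\[
M=\{(x,w)\in(\R^{D-1}\setminus K)\times\C:\ |w|^2=f(x)\},\qquad w=\sqrt f\,e^{i\kappa\tau},\quad\kappa=\frac n{2\e}.
\]
The circle acts on $w$, and we set $\sigma(x,w)=(x,\bar w)$. \emph{All tensors on $M$ are complex, invariant under $S^1\times G$, and satisfy $\sigma^*h=\bar h$.} They form a real vector space. On $\{f>0\}$ the substitution $dt=i\,d\tau$ turns them into real tensors on $\R_t\times\{r>\e\}$ which are invariant under $\partial_t$ and $G$, and therefore under $T$. It commutes with taking the Ricci tensor. The first approximation is
\begin{equation}\label{g0}
g^0=\eta+\chi V^2\Big[(f-1)(d\tau+ia)^2+\Big(\frac1f-1\Big)dr^2\Big],
\end{equation}
which is \eqref{shape} for $r\le r_0$. By the choice of $\kappa$, it is smooth and non-degenerate at $w=0$.

We describe tensors in two ways. The \emph{outer representation} consists of the components in the coframe $dt$, $dx+\xi\,dt$. These are the components in an inertial frame. By $T$-invariance, the Lichnerowicz Laplacian of $\eta$ acts on them as the Euclidean operator $-\Delta$.

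For the inner representation consider the Riemannian Schwarzschild manifold
\[
Y=\{(\tilde x,w)\in\R^N\times\C:\ |w|^2=f\},\qquad g_S=\frac4{n^2}f\,d\vartheta^2+|d\tilde x|^2+\Big(\frac1f-1\Big)d\rho^2,
\]
where $\rho=|\tilde x|$ and $\vartheta=\arg w$. It is Ricci flat. Let $x^\perp=\e\tilde x$ be the normal Fermi coordinate. Then the part of $M$ where $r<3r_0$ is an open subset of the bundle over $K$ with fiber $Y$ associated with $NK$. We take as horizontal lift of $X\in TK$ the complex vector $X^H-ia(X)\partial_\tau$, where $X^H$ is the lift given by the normal connection. This splits the complexified tangent bundle, and defines the metric
\[
\tilde g=\e^2g_S\oplus\gamma_K=f(d\tau+ia_K)^2+|Dx^\perp|^2+\Big(\frac1f-1\Big)dr^2+\gamma_K .
\]
The subscript $K$ denotes restriction to $K$, and $Dx^\perp$ is the covariant differential. The \emph{inner representation} of a tensor is the corresponding tensor over $TY\oplus TK$, with vertical indices rescaled so that $\tilde g$ becomes $g_S\oplus\gamma_K$. In it, the reality condition says that complex conjugation agrees with pull-back by $\sigma$ in each fiber.

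We write $\nabla_S$ for the covariant derivative of $g_S$ along the fibers, and $\nabla_y$ for the covariant derivative along $K$ induced by the connections of $NK$ and $TK$. Both are real. The operator $L$ is the Lichnerowicz Laplacian of $g_S$, acting in each fiber, with the indices in $TK$ treated as labels.

Each representation gives a Hermitian norm $|\cdot|$, and the two norms are uniformly equivalent on $\{2\e\le r<3r_0\}$. For an admissible family, $h=\OO(\omega)$ means that $h$ and each of its iterated derivatives of the following kinds are bounded by a multiple of $\omega$:
\begin{itemize}
\item $\rho\nabla_S$, $\nabla_y$, $\e\partial_\e$, $\partial_s$, applied to the inner representation in $\{r<3r_0\}$;
\item $\la x\ra\partial_x$, $\e\partial_\e$, $\partial_s$, applied to the outer representation in $\{r>r_0\}$.
\end{itemize}
In $\{2\e\le r<3r_0\}$ it is equivalent to differentiate the outer representation by $\e\partial_\e$, $\partial_s$ and smooth vector fields tangent to $K$. We set
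\[
\cA^{j,b}=\big\{h:\ h=\OO(\e^j\rho^{-b}\la x\ra^{-\nu})\big\}.
\]
Since $r$ is bounded, $\cA^{j+1,1}\subset\cA^{j,2}$, and the two classes coincide on $\{r\ge r_0\}$.

\subsection{Expansion of the equations}
Let $\mathcal P$ act on inner representations as pull-back by $(\tilde x,w)\mapsto(-\tilde x,\bar w)$, combined with $-1$ on $TK$. Even and odd refer to $\mathcal P$ unless $\sigma$ is named. We write
\[
h\in\Odd\quad\text{if}\quad h=\OO(r)\ \text{ and }\ h+\mathcal Ph=\OO(r^2)\quad\text{in }\{r<3r_0\}.
\]
This class contains $\OO(r^2)$. It is preserved by $\rho\nabla_S$ and by contraction with even tensors that are $\OO(1)$. Along $K$ we have the Taylor expansions
\[
\gamma=\gamma_K+|Dx^\perp|^2-2A\cdot x^\perp+\OO(r^2),\qquad V=V_K+x^\perp\cdot\nabla V+\OO(r^2),
\]
where $A$ is the second fundamental form. Also $a-a_K$ is, up to $\OO(r^2)$, a combination of $dy$ and $Dx^\perp$ with coefficients linear in $x^\perp$. Since $x^\perp$, $dy$, $Dx^\perp$ and $f(d\tau+ia_K)$ are odd,
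\begin{equation}\label{g0odd}
g^0-V_K^2\tilde g\in\Odd .
\end{equation}
For a metric $g$ close to $g^0$ we introduce the measure and the symmetric bilinear form
\[
d\mu=\e^{1-N}d\mathrm{vol}_g,\qquad Q(h,k)=\int_M\la\Delta_Lh,k\ra_g\,d\mu ,
\]
where $Q$ is understood after one integration by parts. Both are real, as one sees in the Lorentzian picture. Put $\hat\nabla=(\nabla_S,\e\nabla_y)$ and $\jmath h=(\hat\nabla h,h/\rho)$.

\begin{lemma}\label{l:op}
Let $g-g^0\in\cA^{1,2}\cap\Odd$. Then in $\{r<3r_0\}$
\begin{equation}\label{op}
\e^2V_K^2\Delta_Lh=Lh+\e^2\nabla_y^*\nabla_yh+\OO(r)*\big(\hat\nabla^2h,\ \rho^{-1}\hat\nabla h,\ \rho^{-2}h\big).
\end{equation}
If $h$ is supported in this region, then $Q(h,k)=Q_0(h,k)+Q'(h,k)$, where
\begin{equation}\label{form}
Q_0(h,k)=\int_K\int_Y\la Lh,k\ra+\e^2\la\nabla_yh,\nabla_yk\ra,\qquad Q'(h,k)=\int_K\int_Y\mathcal B(\jmath h,\jmath k),
\end{equation}
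with $\mathcal B\in\Odd$. Here $K$ carries the measure $V^{D-6}d\mathrm{vol}_\gamma$. The same holds for $\square$, with $V^{D-4}$ in place of $V^{D-6}$.
\end{lemma}

\begin{proof}
Let $\bar\nabla$ be the following connection preserving the splitting. Along the fibers it is $\nabla_S$. Along horizontal lifts it is the Lie derivative on vertical fields and the Levi-Civita connection on $TK$. It preserves $\tilde g$. On $S^1$-invariant tensors the term $a(X)\partial_\tau$ in the lift has no effect, so $\bar\nabla=\e^{-1}\hat\nabla$.

The torsion $\Theta$ of $\bar\nabla$ is the curvature of the horizontal distribution. It equals $\pm i\,da_K\otimes\partial_\tau+\OO(r)$, so $r\Theta\in\Odd$. The curvature of $\bar\nabla$ is the sum of $\e^{-2}\Rm_S$, the curvature of $K$, and vertical derivatives of $\Theta$. Moreover $r\bar\nabla g\in\Odd$, by \eqref{g0odd} and because $dV_K$ is odd. The Levi-Civita connection of $g$ is $\bar\nabla+\Gamma$ with $\Gamma=g^{-1}*(\bar\nabla g+g*\Theta)$. Therefore
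\begin{equation}\label{curv}
r\Gamma\in\Odd,\qquad r^2\big(\Rm_g-\e^{-2}\Rm_S\big)\in\Odd ,
\end{equation}
for the curvature tensors of type $(1,3)$. Inserting \eqref{g0odd} and \eqref{curv} in the definitions gives the result.
\end{proof}

For $r_0$ small the right-hand side of \eqref{op} is an elliptic system. For $r>r_0$ the operator is a small perturbation of $-\Delta$. Thus local elliptic estimates are available on all of $M$, at the scale $\ell$ and uniformly in $\e$. Where $\rho\ge2$ they are applied to functions of $x$ alone.

\begin{lemma}\label{l:ric}
The tensor $\Ric(g^0)$ vanishes for $r\ge2r_0$. In $\{r<3r_0\}$,
\[
\e^2\Ric(g^0)=\e F+\OO(\e^2\rho^{-n}),
\]
where $F=\OO(\rho^{-n-1})$ is odd. The purely vertical part of $F$ is the sum of $\nabla_S^2(\mathbf H(\Phi)\cdot\tilde x)$, a multiple of $g_S$, and a tensor which is odd under $\sigma$.
\end{lemma}

\begin{proof}
For $\rho\ge2$ use the coframe $\sqrt f(d\tau+ia_K)$, $dr/\sqrt f$, $rD(x^\perp/r)$, $dy$. The components of $g^0$, and $r$ times the structure functions, are smooth functions of $(y,x^\perp/r,r,\rho^{-n})$. Hence so are the components of $r^2\Ric(g^0)$. They vanish for $\rho^{-n}=0$ because $\eta$ is flat, and for $r=0$ because $g_S$ is Ricci flat. Taylor's formula in $r$ gives the expansion. For $\rho\le2$ we use Taylor's formula in $\e$ instead. By \eqref{curv}, $F$ is odd.

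Being the first order term, $F$ is the sum of the contributions of $a$, $A$ and $V$. By the Kaluza--Klein formulas, $a$ enters the Ricci tensor only through $da$. The part linear in $da$ has exactly one index along $d\tau+ia$, so it is odd under $\sigma$; the quadratic part does not contribute to $F$. Next, the vertical Ricci tensor of a metric $g_S+\gamma_{ab}(\tilde x)dy^ady^b$ is $-\nabla_S^2\log\sqrt{\det\gamma_{ab}}$, up to terms quadratic in $d\gamma_{ab}$. Thus $A$ contributes $\nabla_S^2(H\cdot\tilde x)$. Finally, the conformal factor $V^2$ contributes $-(D-2)\nabla^2_S(\tilde x\cdot\nabla^\perp\log V)$ and a multiple of the metric.
\end{proof}

\section{Construction of approximate solutions}\label{s:app}

The construction rests on two linear results, one in the fibers and one in the whole space. The first is proved in the Appendix. Tensors on $Y$ are always $S^1$-invariant, and decay rates include all derivatives $\rho\nabla_S$.

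\begin{proposition}\label{p:model}
Let $n\ge3$, and let $L$ act on functions, one-forms and symmetric two-tensors on $Y$.

{\rm(a)} There are harmonic functions $u_i=\tilde x_i+O(\rho^{1-n})$, $1\le i\le N$. The tensors $Z_i=\nabla_S^2u_i$ are non-zero, trace free, divergence free and $O(\rho^{-n-1})$. They span the space $\cZ_0$ of solutions of $Lh=0$ which are $O(\rho^{-b})$ for some $b>0$.

{\rm(b)} The sum $\cZ_-$ of the negative eigenspaces of $L$ has finite dimension, and its elements decay exponentially. The space $\cZ=\cZ_-\oplus\cZ_0$ consists of two-tensors which are even under $\sigma$. If $\Pi$ is the $L^2$-projection onto $\cZ$, then for compactly supported $h$
\begin{equation}\label{coer}
\int_Y\la Lh,\bar h\ra\ge c_0\int_Y\big(|\nabla_Sh|^2+\rho^{-2}|h|^2\big)-C\|\Pi h\|_{L^2}^2 .
\end{equation}

{\rm(c)} There is a linear map $F\mapsto h$, commuting with $O(N)$, $\sigma$ and conjugation, such that $Lh=F-c\cdot Z$, where $c\in\C^N$ is determined by $\int_Y\la F-c\cdot Z,Z_i\ra=0$ for all $i$. It is continuous from $O(\rho^{-b-2})$ to $O(\rho^{-b})$ for $b=1$ and $b=2$.
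\end{proposition}

By equivariance, the map in (c) can be applied in all fibers at once, and it then commutes with $\nabla_y$.

\begin{lemma}\label{l:outer}
Let $F\in\ell^{-2}\cA^{j,1}$ vanish for $\rho\le2$, and extend its outer representation by zero to $\R^{D-1}$. Then the Newtonian potential $h=(-\Delta)^{-1}F$ satisfies the estimates of $\cA^{j,1}$ in $\{\rho\ge2\}$.
\end{lemma}

\begin{proof}
After division by $\e^{j+1}$ we have $|F|\le Cr^{-3}\la x\ra^{-\nu-2}$. Since $2<3<N$ and $0<\nu<D-3$, integration against the Newtonian kernel gives $|h|\le Cr^{-1}\la x\ra^{-\nu}$. Interior estimates give the same bound for $\ell^i\partial^ih$.

Let $X$ be $\e\partial_\e$, $\partial_s$, or a compactly supported vector field tangent to $K$. Then $[X,\Delta]$ is a second order operator in $x$ with uniformly smooth, compactly supported coefficients. So $-\Delta Xh=XF+[X,\Delta]h$ obeys the same bounds as $F$. Since $Xh$ is smooth and decays, it obeys the same bounds as $h$. Higher derivatives follow by induction.
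\end{proof}

We shall solve approximately the equation in Bianchi--DeTurck gauge,
\[
E(g):=\Ric(g)+\delta_g^*\beta_{g^0}g=0 .
\]
By \eqref{ids}, $E(g^0)=\Ric(g^0)$ and $DE(g^0)=\frac12\Delta_L$.

\begin{proposition}\label{p:app}
For every integer $I\ge2$ one can assign to each pair $(\e,\Phi)$ a metric $g$ and a $G$-invariant normal field $c$ in such a way that, for every admissible family,
\begin{gather}
g-g^0\in\cA^{1,2}\cap\Odd,\qquad c=\e\,\mathbf H(\Phi)+\OO(\e^2),\label{app1}\\
E(g)-\e^{-2}\chi\,c\cdot Z\in\ell^{-2}\cA^{I,2}.\label{app2}
\end{gather}
Moreover, there is an admissible family $\Phi_\e=\OO(\e)$ for which $c=\OO(\e^I)$.
\end{proposition}

\begin{proof}
We construct $g_j\in g^0+\cA^{1,2}$ and $c_j$ such that
\[
F_j:=E(g_j)-\e^{-2}\chi\,c_j\cdot Z\in\ell^{-2}\cA^{j,2}.
\]
By Lemma \ref{l:ric}, and since $n\ge3$, we may start with $g_1=g^0$ and $c_1=0$. In this proof $\Delta_L$ refers to $g^0$.

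\smallskip
\emph{The inner correction.} We have $\e^2\chi F_j=\OO(\e^j\rho^{-4})$. Proposition \ref{p:model}(c) gives $h'_j=\OO(\e^j\rho^{-2})$ and $c'_j=\OO(\e^j)$ with
\[
Lh_j'=-2V_K^2\big(\e^2\chi F_j-c_j'\cdot Z\big).
\]
When \eqref{op} is applied to $\chi h'_j$, every term other than $\chi Lh'_j$ gains a factor $r=\e\rho$ or is supported in $\{r\ge r_0\}$. The term $(1-\chi^2)F_j$ is also supported there. Hence
\[
F_j':=F_j+\tfrac12\Delta_L(\chi h_j')-\e^{-2}\chi\,c_j'\cdot Z\in\ell^{-2}\cA^{j+1,1}.
\]

\smallskip
\emph{The outer correction.} Let $\psi=\psi(\rho)$ vanish for $\rho\le2$ and equal $1$ for $\rho\ge3$. Put $h_j''=-2\psi(-\Delta)^{-1}(\psi F_j')$. By Lemma \ref{l:outer}, $h_j''\in\cA^{j+1,1}$. In $F'_j+\frac12\Delta_Lh''_j$ each remaining term is supported in $\{\rho\le3\}$ or contains a factor coming from $g^0-\eta=\OO(\rho^{-n})$. So this sum lies in $\ell^{-2}\cA^{j+1,2}$.

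Set $h=\chi h_j'+h_j''\in\cA^{j,2}$, $g_{j+1}=g_j+h$ and $c_{j+1}=c_j+c_j'$. The expression $E(g_j+h)-E(g_j)-\frac12\Delta_Lh$ consists of products of $h$ with $h$ or with $g_j-g^0$, carrying two derivatives or equivalent curvature factors. It therefore lies in $\ell^{-2}\cA^{j+1,2}$. This completes the induction, and we take $g=g_I$, $c=c_I$.

\smallskip
\emph{The first order terms.} We have $g-g^0-\chi h_1'\in\cA^{2,1}$. By Lemma \ref{l:ric} the even part of $\e^2\chi F_1$ is $\OO(\e^2\rho^{-3})$, so the even part of $h_1'$ is $\OO(\e^2\rho^{-1})$. Hence $g-g^0\in\Odd$.

The tensors $Z_i$ are trace free and even under $\sigma$. Being divergence free, they are orthogonal to $\nabla_S^2(u_l-\tilde x_l)$. So Lemma \ref{l:ric} gives $c_1'=\e\mathbf H(\Phi)+\OO(\e^2)$, and \eqref{app1} follows.

\smallskip
\emph{The choice of $\Phi$.} For $\Phi=0$ we have $c=\OO(\e^2)$. Suppose that $\Phi=\OO(\e)$ and $c(\e,\Phi)=\OO(\e^{j+1})$ for some $j\ge1$. Let $\Phi'=-\e^{-j-1}\cJ^{-1}c(\e,\Phi)$. The family $\Phi+s\Phi'$ is admissible, so by \eqref{app1}
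\[
\partial_s\,c(\e,\Phi+s\Phi')=\e\,\cJ\Phi'+\OO(\e^2)+s\,\OO(\e).
\]
Integrating from $s=0$ to $s=\e^j$ gives $c(\e,\Phi+\e^j\Phi')=\OO(\e^{j+2})$. Finitely many such steps produce $\Phi_\e$.
\end{proof}

\section{The existence results: proofs of Theorems \ref{t1} and \ref{t2}}\label{s:exist}

\subsection{The global problem}
From now on $I=20D$, $\Phi=\Phi_\e$, and $g$ is the metric of Proposition \ref{p:app}. Thus $E(g)\in\ell^{-2}\cA^{I,2}$. Let $\cH^j$ be the real Hilbert space of one-forms, or of symmetric two-tensors, with the norm
\[
\|h\|_j^2=\sum_{i\le j}\int_M\ell^{2i-2}|\nabla^ih|^2\,d\mu .
\]
The part of $M$ over a ball of radius comparable to $\ell$ has measure comparable to $\e^{-n}\ell^{D-1}$. The local elliptic and Sobolev estimates therefore give
\begin{gather}
\|h\|_{j+2}\le C\big(\|\ell^2\Delta_Lh\|_j+\|h\|_0\big),\label{ell}\\
|h|\le C\e^{n/2}\ell^{-\frac{D-3}2}\|h\|_D\le C\e^{-p/2}\|h\|_D ,\label{sob}
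\end{gather}
and \eqref{ell} holds for $\square$ too. The next result is proved in Section \ref{s:lin}.

\begin{proposition}\label{p:lin}
Let $j\ge0$.

{\rm(a)} For all small $\e$, the operator $\ell^2\square:\cH^{j+2}\to\cH^j$ has an inverse of norm at most $C$.

{\rm(b)} There is a set $\mathcal E$, with $|(0,\delta)\setminus\mathcal E|=O(\delta^2)$, such that for $\e\in\mathcal E$ the operator $\ell^2\Delta_L:\cH^{j+2}\to\cH^j$ has an inverse of norm at most $C\e^{-3D}$.
\end{proposition}

Part (a) shows that $g$ is almost Ricci flat. Indeed, let $\omega=\beta_{g^0}g$. By \eqref{ids} we have $\square\omega=2\beta_gE(g)$, so $\|\omega\|_j\le C\e^{I-1-n/2}$. On the other hand $\ell\omega\in\cA^{1,2}$ and $2\nu>D-1$, so $\|\ell^2\omega\|_j\le C\e^{-n/2}$. The Cauchy--Schwarz inequality now bounds $\ell\omega$, and we obtain, for every $j$,
\begin{equation}\label{small}
\|\ell\omega\|_j+\|\ell^2\Ric(g)\|_j\le C\e^{9D}.
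\end{equation}

\subsection{Proof of Theorem \ref{t1}}
Let $\e\in\mathcal E$ be small, and let $j=2D$.

\smallskip
\emph{Step 1. The fixed point.} We solve
\begin{equation}\label{nl}
0=\Ric(g+h)+\delta^*_{g+h}\beta_gh=\Ric(g)+\tfrac12\Delta_Lh+\mathcal N(h).
\end{equation}
The remainder $\mathcal N(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients smooth in $h$. By \eqref{sob}, on the ball $\|h\|_{j+2}\le\e^{4D}$ we have
\[
\|\ell^2(\mathcal N(h)-\mathcal N(h'))\|_j\le C\e^{4D-p/2}\|h-h'\|_{j+2}.
\]
By Proposition \ref{p:lin}(b) and \eqref{small}, the map $h\mapsto-2\Delta_L^{-1}(\Ric(g)+\mathcal N(h))$ is a contraction of this ball. Its fixed point solves \eqref{nl}, and it is smooth by elliptic regularity.

Let $g_\e=g+h$. Applying $\beta_{g_\e}$ to \eqref{nl} gives $\square_{g_\e}\beta_gh=0$. As a map from $\cH^2$ to $\cH^0$, the operator $\ell^2\square_{g_\e}$ is a small perturbation of $\ell^2\square_g$, so it is injective. Hence $\beta_gh=0$ and $\Ric(g_\e)=0$.

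By \eqref{sob}, $h$ decays like $|x|^{-(D-3)/2}$, with derivatives. Then \eqref{nl} gives $\Delta h=O(|x|^{-\nu-2})$ in the outer representation. Consequently $g_\e-\eta=O(|x|^{-\nu})$, with derivatives.

\smallskip
\emph{Step 2. The exterior region.} The substitution $dt=i\,d\tau$ turns $g_\e$ into a real Ricci flat metric $\mathbf g_\e$ on $\mathcal W=\R\times\{r>\e\}$, invariant under $T$ and $G$. Since $|g_\e-g^0|\le C\e$, it is Lorentzian, $T+\xi$ is timelike for $r\le r_0$, and $T$ is timelike for $r\ge r_0$. For $r\le r_0$, causal vectors satisfy
\[
\gamma(\dot x,\dot x)+(f^{-1}-1)\dot r^2\le(1+C\e)f\,(\dot t-a(\dot x))^2 .
\]
Since $\sup|a|_\gamma<1$ there, this gives $|\dot x|\le C|\dot t|$ and $|\dot r|\le Cf|\dot t|$. For $r\ge r_0$, causal curves have bounded speed in the inertial frame. So the level sets of $t$ are spacelike, and no causal curve reaches $\{r=\e\}$ or infinity in finite $t$. Thus $\{t=0\}$ is a Cauchy surface of $\mathcal W$.

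\smallskip
\emph{Step 3. The horizon.} Near $\{w=0\}$ we use the coordinates $(w,\zeta)$, where $\zeta$ lies in the unit normal bundle of $K$. By $S^1$-invariance and Whitney's theorem on even functions \cite{Wh},
\[
g_\e=b_0\,dw\,d\bar w+b_1\bar w^2dw^2+b_2w^2d\bar w^2+\bar w\,dw\,\alpha_1+w\,d\bar w\,\alpha_2+g' .
\]
Here the functions $b_i$, the one-forms $\alpha_i$ and the two-tensor $g'$ live on the unit normal bundle and depend smoothly on $|w|^2$. The condition $\sigma^*g_\e=\overline{g_\e}$ says that they are real, and $b_0$ and $g'$ are positive.

The metric $\mathbf g_\e$ is given by the same formula, with $(w,\bar w)$ replaced by the real variables $(\mathsf v,\mathsf u)=\sqrt f\,(e^{\kappa t},e^{-\kappa t})$. It therefore extends smoothly across $\{\mathsf{uv}=0\}$. This set is a bifurcate Killing horizon for $T+\xi=\kappa(\mathsf v\partial_{\mathsf v}-\mathsf u\partial_{\mathsf u})$, with surface gravity $\kappa$. Its bifurcation surface is the unit normal bundle of $K$.

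\smallskip
\emph{Step 4. The spacetime.} The hypersurface $\{\mathsf u=\mathsf v\}$ joins two copies of $\{t=0\}$. It carries smooth vacuum initial data, together with Killing data for $T$ and $\xi$. Let $\mathcal M$ be the maximal globally hyperbolic vacuum development \cite{CG}. The Killing fields extend to $\mathcal M$ \cite{Mo}, and $\mathcal W\subset\mathcal M$ by Step 2.

It remains to see that $\mathcal W=I^+(\mathcal W_\infty)\cap I^-(\mathcal W_\infty)$, where $\mathcal W_\infty=\R\times\{|x|>R\}$ with $R$ large. A causal curve from a point of $\mathcal W$ towards the initial hypersurface stays in $\mathcal W$ until it meets that hypersurface, because $\{t=0\}$ is a Cauchy surface of $\mathcal W$. This gives the inclusion $\supset$. Conversely, the boundaries of $I^\pm(\mathcal W_\infty)$ in $\mathcal W$ are achronal and invariant under $T$ and $\xi$. Every point of $\mathcal W$ lies on a timelike orbit of $T$ or of $T+\xi$, so these boundaries are empty. Since $\mathcal W$ is connected, the inclusion $\subset$ follows. \qed

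\subsection{Proof of Theorem \ref{t2}}\label{s:ex}
Write $\R^{D-1}=\C^3\times\R^{D-7}$ and let $\xi=(iz,0)$. Here $p=3$ and $n=D-6\ge3$. Let $G$ be generated by the flow of $\xi$, the permutations of the $z_j$, the multiplication of each $z_j$ by $d$-th roots of unity, and $O(D-7)$. We claim that for large $d$
\[
K=R_0K_d\times\{0\},\qquad R_0^2=\frac3{n+3},
\]
is a non-degenerate equilibrium. Its normal bundle is trivial, because $K$ is a regular level set. So the claim and Theorem \ref{t1} give the horizon $K_d\times S^{D-5}$. The remaining assertions follow because $b_1(K_d)=(d-1)(d-2)$ and $\pi_1(K_d)$ maps onto a free group of half that rank.

Let $B=K_d/S^1\subset\C P^2$ be the Fermat curve, with the metric for which the Hopf map from the unit sphere is a Riemannian submersion. An invariant submanifold near $K$ lies in $\C^3\times\{0\}$. It is described by a surface $B'$ near $B$ and a function $R=|z|$ on $B'$, and
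\[
\mathcal I=2\pi\int_{B'}\varphi(R)\sqrt{1+R^{-2}|\nabla R|^2},\qquad\varphi(R)=R^3(1-R^2)^{n/2}.
\]
The complex curve $B$ is minimal and $\varphi'(R_0)=0$, so $K$ is critical. Also $R_0^2\varphi''(R_0)/\varphi(R_0)=-6-18/n$. Hence, for $R=R_0(1+v)$, the second variation is a positive multiple of
\[
\mathrm{Area}''(B)+\int_B|\nabla v|^2-\Big(6+\frac{18}n\Big)v^2 .
\]
By Simons \cite{Si}, the Jacobi fields of a compact complex submanifold of a K\"ahler manifold are the holomorphic sections of its normal bundle. For $B$ these are the homogeneous polynomials of degree $d$ modulo $z_1^d+z_2^d+z_3^d$. The only invariant one is zero.

For the second term, $0<6+18/n\le12$. By Lemma \ref{l:fermat}, for large $d$ every non-zero eigenvalue of $-\Delta_B$ on invariant functions exceeds $12$. This proves the claim, with $d_0$ independent of $D$. \qed

\medskip
For a product of odd spheres $S^{p_j}$ of radii $R_j$, take $\xi=(iz,0)$, and let $G$ be the product of the unitary groups of the factors and the orthogonal group of the remaining directions. Then $\mathcal I$ is a multiple of $(1-\sum R_j^2)^{n/2}\prod R_j^{p_j}$. Its logarithm has negative definite Hessian in the variables $R_j^2$, so its maximum is a non-degenerate equilibrium.

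\section{The linear theory: proof of Proposition \ref{p:lin}}\label{s:lin}

We write $\|\cdot\|=\|\cdot\|_1$. The form $Q$ is bounded and symmetric on $\cH^1$, so it is represented by a bounded self-adjoint operator $\mathsf A$. By \eqref{ell}, part (b) follows once we show that the spectrum of $\mathsf A$ stays at distance $c_0\e^{3D}$ from $0$ for $\e\in\mathcal E$. Part (a) is treated in the same way.

\smallskip
\emph{Step 1. A projection.} The spaces $\cZ$ form a vector bundle over $K$. For its $G$-invariant sections we set
\[
|z|_\e^2=\int_K|z|^2+\e^2|\nabla_yz|^2,\qquad m(z,z')=\int_K\e^2\la\nabla_yz,\nabla_yz'\ra+\la Lz,z'\ra ,
\]
using the inner product of $L^2(Y)$ in the fibers. Let $Ph=\chi z_h$ be the fiberwise $L^2$-orthogonal projection of $h$ onto $\chi\cZ$. It commutes with $\nabla_y$. The section $z_h$ is real, because the elements of $\cZ$ are even under $\sigma$.

Since $n\ge3$, we have $\rho Z_i\in L^2(Y)$. Therefore $\|\chi z\|$ is comparable to $|z|_\e$, and
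\begin{equation}\label{proj}
|z_h|_\e\le C\|h\|,\qquad |z_h|_\e=o(1)\|h\|\quad\text{if $h=0$ for $\rho\le\e^{-1/3}$}.
\end{equation}
For a unit element $z\in\cZ$ we have $\|\rho[L,\chi]z\|_{L^2(Y)}\le C\e^{(n+2)/2}$ and $\int_Y(1-\chi^2)|z|^2\le C\e^n$. So \eqref{form} and $|\mathcal B|\le C\e\rho$ give, for all $k\in\cH^1$,
\begin{equation}\label{block}
\begin{gathered}
Q(\chi z,k)=m(z,z_k)+Q'(\chi z,k)+O(\e^2)|z|_\e\|k\|,\\
|Q'(\chi z,k)|\le C\e|z|_\e\|k\| .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 2. A G\aa rding inequality, and the proof of part (a).} Choose functions $\chi_1,\chi_2$ of $\log r/\log\e$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $r\le\e^{2/3}$ and $\chi_1=0$ for $r\ge\e^{1/3}$. Then $\ell|\nabla\chi_i|\le C/|\log\e|$. Let $\mathcal C_1$ be complex conjugation of the inner representation, and let $\mathcal C_2$ be the reflection $dt\mapsto-dt$ of the outer representation. Both preserve our class of tensors. Put $\mathcal C=\chi_1^2\mathcal C_1+\chi_2^2\mathcal C_2$, which is bounded on $\cH^1$. Then
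\[
Q(h,\mathcal Ch)=\sum_{i=1,2}Q(\chi_ih,\mathcal C_i\chi_ih)+o(1)\|h\|^2 .
\]
On the support of $\chi_1$ we have $\mathcal B=o(1)$, and we apply \eqref{form} and \eqref{coer}. On the support of $\chi_2$ we have $g=\eta+o(1)$, with derivatives at the scale $\ell$. So, up to $o(1)\|h\|^2$, the second term is a positive multiple of $\e^{-n}\int|\partial(\chi_2h)|^2dx$. This controls $\|\chi_2h\|^2$ by Hardy's inequality $\int\ell^{-2}u^2\le C\int|\partial u|^2$, which holds because $N\ge3$. Using $\rho Z_i\in L^2$ again to compare $\Pi(\chi_1h)$ with $z_h$, we get
\begin{equation}\label{gar}
Q(h,\mathcal Ch)\ge c_0\|h\|^2-C\|z_h\|^2_{L^2(K)} .
\end{equation}
For $\square$ the same argument gives \eqref{gar} without the last term, since $\cZ$ contains no one-forms. A self-adjoint operator whose norm is bounded below on unit vectors is invertible. This proves (a), and so \eqref{small} is available.

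Suppose that $z_h$ is orthogonal to the eigensections of $\nabla_y^*\nabla_y$ with eigenvalue below $R\e^{-2}$. Then $\|z_h\|_{L^2}^2\le CR^{-1}\|h\|^2$. For a large fixed $R$, \eqref{gar} then gives $\|\mathsf Ah\|\ge c_0\|h\|$. By Weyl's law these are at most $C\e^{-p}$ conditions on $h$. Hence
\begin{equation}\label{count}
\text{the spectrum of $\mathsf A$ in $(-c_0,c_0)$ consists of at most $C\e^{-p}$ eigenvalues},
\end{equation}
counted with multiplicity.

\smallskip
\emph{Step 3. The shape of an almost null vector.} In this step and the next we consider a sequence $\e\to0$ and tensors $h$ such that
\begin{equation}\label{null}
\|h\|=1,\qquad|Q(h,k)|\le C\e^D\|k\|\quad\text{for all }k\in\cH^1 .
\end{equation}
Write $h=\chi z+h^\perp$ with $z=z_h=e+\Psi\cdot Z$, where $e$ is a section of $\cZ_-$ and $\Psi$ is a normal field.

Take $k=(1-P)\mathcal Ch^\perp$. Since $P\mathcal C_1h^\perp=0$, \eqref{proj} gives $\|P\mathcal Ch^\perp\|=o(1)\|h^\perp\|$. So $Q(h^\perp,k)\ge c_0\|h^\perp\|^2$ by \eqref{gar}. Since $z_k=0$, \eqref{block} and \eqref{null} give $|Q(h^\perp,k)|\le C\e\|k\|$. Therefore $\|h^\perp\|\le C\e$. Testing \eqref{null} with $\chi z'$ and using \eqref{block} again, we find
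\begin{equation}\label{red}
m(z,z')=-Q'(\chi z,\chi z')+O(\e^2)|z'|_\e .
\end{equation}
In particular, for every section $e'$ of $\cZ_-$,
\begin{equation}\label{ee}
|m(e,e')|\le C\e|e'|_\e .
\end{equation}

We claim that $\Psi$ is bounded in $H^1(K)$. Take $z'=\Psi\cdot Z$ in \eqref{red}. The left-hand side is a positive multiple of $\e^2\|\nabla_y\Psi\|_{L^2}^2$. Integration over the fibers gives
\[
Q'(\chi z,\chi\Psi\cdot Z)=\e\int_KB_1(z,\Psi)+B_2(\e\nabla_yz,\Psi)+B_3(z,\e\nabla_y\Psi)+B_4(\e\nabla_yz,\e\nabla_y\Psi),
\]
where the bilinear forms $B_i$ are bounded in $C^1(K)$. Recall that $|z|_\e\le C$. After an integration by parts in $B_2$, the last three integrals are $O(\e)\|\Psi\|_{H^1}$. The first integral has two parts.
\begin{itemize}
\item All the $Z_i$ are odd, so only the even part of $\mathcal B$ contributes to $B_1(\Psi\cdot Z,\Psi)$. This part is $\OO(\e^2\rho^2)$, and hence $\int_KB_1(\Psi\cdot Z,\Psi)=O(\e)$.
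\item Since $L$ is invertible on $\cZ_-$, we can write $B_1(e,\Psi)=\la Le,e'\ra$ with $\|e'\|_{H^1}\le C\|\Psi\|_{H^1}$. By \eqref{ee},
\[
\int_KB_1(e,\Psi)=m(e,e')-\e^2\int_K\la\nabla_ye,\nabla_ye'\ra=O(\e)\|\Psi\|_{H^1}.
\]
\end{itemize}
Altogether $\|\nabla_y\Psi\|_{L^2}^2\le C(1+\|\Psi\|_{H^1})$, which proves the claim.

\smallskip
\emph{Step 4. The translation part tends to zero.} Fix a smooth invariant normal field $\Phi'$. We apply Proposition \ref{p:app} to the family $\Phi_\e+s\Phi'$ and differentiate \eqref{app2} at $s=0$. Let a dot denote this derivative, and put $\alpha=\dot\omega-\beta_g\dot g$. By \eqref{ids},
\begin{equation}\label{diff}
\tfrac12\Delta_L\dot g+\delta^*\alpha=\e^{-2}\chi\,\dot c\cdot Z+\mathcal R,\qquad\dot c=\e\,\cJ\Phi'+O(\e^2).
\end{equation}
Each term of $\mathcal R$ contains $\omega$, or $c=\OO(\e^I)$, or the derivative of the remainder in \eqref{app2}. So $\|\ell^2\mathcal R\|_0\le C\e^{9D}$ by \eqref{small}.

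The tensors $\dot g$ and $\ell\alpha$ are $\OO(\la x\ra^{-\nu})$, and hence $\|\dot g\|+\|\ell^2\alpha\|\le C\e^{-n/2}$. By part (a) we can solve $\square X=\alpha$ with $\|X\|_3\le C\e^{-n/2}$. Put $k=\frac12\dot g+\delta^*X$, so that $\|k\|\le C\e^{-1-n/2}$. By \eqref{ids} the left-hand side of \eqref{diff} equals $\Delta_Lk-\mathcal L_X\Ric(g)$. Moreover $\|\ell^2\mathcal L_X\Ric(g)\|_0\le C\e^{8D}$ by \eqref{sob} and \eqref{small}.

We pair \eqref{diff} with $h$ and use \eqref{null}. Since $D-1-n/2>1$, we obtain
\[
o(\e)=\e^{-2}\int_M\la h,\chi\,\dot c\cdot Z\ra_g\,d\mu=\e\,\|Z_1\|_{L^2}^2\int_K\Psi\cdot\cJ\Phi'\;V^{D-4}d\mathrm{vol}_\gamma+o(\e).
\]
In the last equality we replaced $g$ by $V_K^2\tilde g$, which is allowed because $\|r\chi Z_i\|_{L^2(Y)}\le C\e^{1/2}$. As $\cJ$ is onto, $\Psi$ tends weakly to $0$. By Step 3 it tends to $0$ in $L^2(K)$, and $|\Psi\cdot Z|_\e\to0$.

Thus $\|h-\chi e\|\to0$, and $|e|_\e\ge c_0$. Since $L$ is negative on $\cZ_-$, \eqref{ee} with $e'=e$ gives $\|e\|^2_{L^2}\le C\e^2\|\nabla_ye\|^2_{L^2}+C\e$. We have shown that \eqref{null} implies
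\begin{equation}\label{shape2}
\|h-\chi e\|=o(1),\qquad\e^2\|\nabla_ye\|^2_{L^2}\ge c_0 .
\end{equation}

\smallskip
\emph{Step 5. Spectral gaps.} Fix a small $\e_0$, and let $\theta=\log(\e/\e_0)$ be close to $0$. We identify the spaces $\cH^1$ for different $\theta$ by the transport equation
\[
\chi\,\partial_\theta^{\rm in}h+(1-\chi)\,\partial_\theta^{\rm out}h=0,
\]
where the two derivatives act on the inner and outer representations. In $\{r\le r_0\}$ this keeps the inner representation fixed, and in $\{r\ge2r_0\}$ the outer one. In between it is transport along $\chi r\partial_r$ with uniformly smooth coefficients. The norms are therefore uniformly equivalent.

Let $Q_\theta$ be the resulting forms, and let $\mathsf A_\theta$ represent them in the inner product at $\theta=0$. All our estimates include the derivative $\e\partial_\e$, so $\mathsf A_\theta$ is continuously differentiable and $\|\partial_\theta\mathsf A_\theta\|\le C$. Let $h$ satisfy \eqref{null}. We differentiate \eqref{form}, using $\Phi_\e=\OO(\e)$, the exponential decay of $\cZ_-$, and \eqref{shape2}. This gives
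\begin{equation}\label{cross}
\partial_\theta Q_\theta(h,h)=2\e^2\|\nabla_ye\|_{L^2}^2+o(1)\ge c_0 .
\end{equation}
It is here that we need $e$ to be real.

By \eqref{count} there is $\lambda\in(\e_0^D,2\e_0^D)$ such that $\pm\lambda$ are at distance at least $c_0\e_0^{D+p}$ from the spectrum of $\mathsf A_0$. They remain in the resolvent set for $\theta$ in an interval $J$, centered at $0$, of length comparable to $\e_0^{D+p}$. On $J$ the spectrum in $(-\lambda,\lambda)$ consists of a fixed number, at most $C\e_0^{-p}$, of eigenvalues. In increasing order they are Lipschitz functions of $\theta$. Almost everywhere, the derivative of each is $\partial_\theta Q_\theta(h,h)$ for some unit eigenvector $h$ \cite[Chapter II]{Ka}. Such an $h$ satisfies \eqref{null} after normalization, so by \eqref{cross} these derivatives are at least $c_0$.

It follows that the set of $\theta\in J$ for which some eigenvalue has modulus below $\e_0^{3D}$ has measure at most
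\[
C\e_0^{3D-p}\le C\e_0|J| .
\]
We cover $(0,\delta)$ by the corresponding intervals in $\e$, with bounded overlap, and remove these exceptional sets. What remains is the required set $\mathcal E$. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{p:model}}
For large $\rho$, the components of an invariant tensor in an asymptotically Cartesian frame are functions on $\R^N$. On them
\[
L=-\Delta+O(\rho^{-n})\partial^2+O(\rho^{-n-1})\partial+O(\rho^{-n-2}).
\]
We use the following standard facts about such formally self-adjoint operators \cite{LM,Ba}. For $0<b<n$, $L$ is Fredholm between the weighted H\"older spaces with decay $\rho^{-b}$ and $\rho^{-b-2}$. The elements of its kernel have the form $h_\infty\rho^{-n}+O(\rho^{-n-1/2})$ with $h_\infty$ constant, and its range is the annihilator of the kernel.

On functions and one-forms $L=\nabla^*\nabla$, and the kernel is trivial by the maximum principle. Since $\nabla_S^2\tilde x_i=O(\rho^{-n-1})$, this yields the functions $u_i$. As $Y$ is Ricci flat, the $Z_i$ are trace free, divergence free, and annihilated by $L$. They are non-zero because $Y$ is not flat.

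Let $h$ be a real decaying two-tensor with $Lh=\lambda h$, $\lambda\le0$. Trace and divergence commute with $L$, so $\tr h=0$ and $\dv h=0$. Hence $2D\Ric[h]=\lambda h$. We treat separately the parts of $h$ that are odd and even under $\sigma$.

\smallskip
\emph{Odd tensors.} Here $h=2f\,d\vartheta\,\alpha$, where $\alpha$ is a smooth one-form on $\{\rho\ge1\}\subset\R^N$. By the Kaluza--Klein formulas, $\int\la D\Ric[h],h\ra$ is a positive multiple of $\int f|d\alpha|^2$. So $\lambda<0$ forces $h=0$. If $\lambda=0$, then $\alpha=d\psi$ with $\psi\to0$ at infinity. Then $h$ is a multiple of $\delta^*X$ with $X=\psi\partial_\vartheta$. By \eqref{ids}, $X$ is harmonic, so $X=0$.

\smallskip
\emph{Even tensors with $\lambda=0$.} This is a linearized static uniqueness theorem. It was obtained by separation of variables in \cite{IK}. We give a direct proof, which uses the conformal change of \cite{BM} and a linear version of the identity of \cite{Ro}.

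Write a static metric as $\frac4{n^2}v^2d\vartheta^2+g'$, and put
\[
\hat g=(1+v)^{4/n}g',\qquad U=\frac{1-v}{1+v},\qquad W=U^{-2/n}.
\]
In terms of $\hat g$, the static vacuum equations say that the scalar curvature vanishes, that $\Delta U=0$, and that $(1-U^2)\Ric=(-2U\nabla^2U+\frac{2N}n\,dU^2)^\circ$. Here $\circ$ denotes the trace free part. Equivalently,
\begin{equation}\label{static}
2W\Delta W=N|\nabla W|^2,\qquad(\nabla^2W)^\circ=\frac{W^{n+1}-W}n\,\Ric .
\end{equation}
For $g_S$, the metric $\hat g$ is Euclidean on $\{\zeta\in\R^N:\varrho=|\zeta|\ge1\}$, and $W=\varrho^2$.

Let a dot denote the variation in the direction $h$. Let $S$ and $q$ be the variations of $\Ric(\hat g)$ and $\Delta_{\hat g}W$. All these are smooth up to $\varrho=1$, and $S$ is trace free and divergence free. The expansion of $h$ gives $\dot{\hat g}=O(\varrho^{-n})$ and $\dot W=\mathrm{const}\cdot\varrho^2+O(\varrho^{3/2})$. So $q$ is bounded, and $\tilde S:=\varrho^{2n+2}S$ tends to $0$ at infinity by \eqref{static}. Since $h$ is smooth and invariant at $w=0$, the variations of $v$ and of $|dv|$ vanish there. By the first equation of \eqref{static}, $q=0$ on $\{\varrho=1\}$.

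The divergence of the second equation of \eqref{static} gives
\[
dq=\frac{2N}n(\varrho^{2n}-1)\,S(\zeta,\cdot),
\]
and the one-form $S(\zeta,\cdot)$ is divergence free. Therefore $M_q(R)=\int_{S^{N-1}}q(R\,\cdot)^2$ satisfies
\[
\frac{R^{N-1}}{R^{2n}-1}M_q'(R)=2\int_{1<\varrho<R}\frac{|\nabla q|^2}{\varrho^{2n}-1}.
\]
If $q\not\equiv0$, then $M_q'\ge c_0R^{n-1}$ for large $R$, which contradicts the boundedness of $q$. So $q=0$ and $S(\zeta,\cdot)=0$.

Next we linearize the commutation formula
\[
\Delta\nabla_i\nabla_jW=\nabla_i\nabla_j\Delta W+(\nabla_i\Ric_{jl}+\nabla_j\Ric_{il}-\nabla_l\Ric_{ij})\nabla^lW+\Rm*(\nabla^2W)^\circ .
\]
Using $S(\zeta,\cdot)=0$, we get $\frac1n\Delta\big((\varrho^{2n+2}-\varrho^2)S\big)=-4S-2\varrho\,\partial_\varrho S$ for each Cartesian component. In terms of $\tilde S$ this reads
\[
\frac{\varrho^{2n+2}-\varrho^2}n\,\Delta\tilde S+6\varrho\,\partial_\varrho\tilde S-6n\tilde S=0 .
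\]
This excludes a positive maximum and a negative minimum, both in the interior and on $\{\varrho=1\}$. Hence $S=0$.

The variation of $\nabla^2W-2\hat g$ therefore vanishes. This says that $\mathcal L_\zeta\dot{\hat g}-2\dot{\hat g}$ is a Lie derivative of the flat metric. So the components of the linearized curvature tensor are homogeneous of degree $-2$. They are also $O(\varrho^{-n-2})$, so they vanish. The domain is simply connected, hence $\dot{\hat g}=\mathcal L_X\hat g$ for a field $X$ which is smooth up to $\varrho=1$. After subtracting a rotation, $X$ has a limit at infinity.

The function $\dot W-XW$ has zero Hessian. By adding a constant vector to $X$ we make it constant, and then it vanishes by the first equation of \eqref{static}. Thus $h=\mathcal L_Xg_S$ on $\{w\ne0\}$, and $X$ is harmonic by \eqref{ids}. For suitable constants $b_i$, the function $|X-\sum b_i\nabla u_i|$ tends to $0$ at infinity. It is bounded, and subharmonic off a submanifold of codimension two. So it vanishes, and $h=2\sum b_iZ_i$. This proves (a).

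\smallskip
Part (c) follows from (a) and the Fredholm theory, since $Z_i=O(\rho^{-4})$ and $2<n$. We normalize $h$ to be orthogonal to $\chi'\cZ_0$, for a fixed radial cut-off $\chi'$ with large compact support.

For (b), Hardy's inequality on $Y$ shows that $\int|\nabla_Sh|^2$ controls $\int\rho^{-2}|h|^2$. The curvature term is a compact perturbation of this form, because $\Rm_S=O(\rho^{-n-2})$. So the negative spectrum is finite, and its eigentensors decay exponentially. We have seen that they are even under $\sigma$. The form $\int\la Lh,\bar h\ra$ is non-negative on the orthogonal complement of $\cZ_-$. Its null vectors there are finite energy solutions of $Lh=0$; these are $O(\rho^{-n/2})$, so they lie in $\cZ_0$. The projection $\Pi$ is continuous in the energy norm because $\rho Z_i\in L^2$. By compactness the form is coercive on $\ker\Pi$, which gives \eqref{coer}. \qed

\subsection{An eigenvalue estimate on Fermat curves}

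\begin{lemma}\label{l:fermat}
Let $\lambda_d$ be the first non-zero eigenvalue of $-\Delta_B$ on $G$-invariant functions. Then $\lambda_d^{-1}\le\frac1{24}+\frac Cd$.
\end{lemma}

\begin{proof}
An invariant function $v$ descends, through $\zeta_j=z_j^d$, to a function on the line $\{\zeta_1+\zeta_2+\zeta_3=0\}$ which is invariant under permutations. We compute the Rayleigh quotient on this line. Let $\mathsf E$ be the Dirichlet integral of $v$, which depends only on the conformal structure. In a holomorphic coordinate the area density is
\[
\frac14\Delta\log\sum_j|\zeta_j|^{2/d}=\frac1{d^2}\bigg(\sum_j\pi_j\Big|\frac{\zeta_j'}{\zeta_j}\Big|^2-\Big|\sum_j\pi_j\frac{\zeta_j'}{\zeta_j}\Big|^2\bigg),\qquad\pi_j=\frac{|\zeta_j|^{2/d}}{\sum_l|\zeta_l|^{2/d}} .
\]
The line minus the three points $\zeta_j=0$ is the union of a fixed compact core and three permuted cylindrical ends. One end is
\[
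\zeta=\big(1-\tfrac12\zeta_3,\ -1-\tfrac12\zeta_3,\ \zeta_3\big),\qquad\zeta_3=e^{-s-i\phi},\quad s\ge1 .
\]
On the core the density is $O(d^{-2})$. On the ends it is $d^{-2}\big(q(1-q)+O(e^{-s})\big)$, where $q=(1+2e^{2s/d})^{-1}$. Note that $dq/ds=-\frac2dq(1-q)$, and that $q$ ranges over $(0,q_0)$ with $q_0<\frac13$.

Let $\bar v(s)$ be the mean of $v$ in $\phi$, which is the same on the three ends. Subtract a constant from $v$ so that $\int\bar v\,dq=0$. The first non-zero eigenvalue of the Legendre operator $-\partial_q\,q(1-q/q_0)\,\partial_q$ on $(0,q_0)$ is $2/q_0>6$. Hence
\[
\int_1^\infty\bar v_s^2\,ds=\frac2d\int_0^{q_0}q(1-q)\bar v_q^2\,dq\ge\frac{12}d\int_0^{q_0}\bar v^2\,dq=\frac{24}{d^2}\int_1^\infty q(1-q)\bar v^2\,ds .
\]
So the main term of the density, applied to $\bar v$, contributes at most $\mathsf E/24$ to $\int v^2$.

By Poincar\'e's inequality, the oscillation $v-\bar v$, the core, and the terms $O(e^{-s})$ contribute at most $Cd^{-2}(\mathsf E+\bar v(1)^2)$. Finally $|\bar v(s)-\bar v(1)|^2\le s\,\mathsf E$, and averaging with respect to $dq$ gives $\bar v(1)^2\le Cd\,\mathsf E$. Altogether $\int v^2\le(\frac1{24}+\frac Cd)\mathsf E$.
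\end{proof}

\end{document}
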